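\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,left=3.2cm,right=3.2cm,top=3.6cm,bottom=3.6cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Sp}{\mathbb{S}^1}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\homeo}{\mathrm{Homeo}}
\newcommand{\prob}{\mathrm{Prob}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\title{Lattice embeddings of Thompson's groups $F$ and $T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a locally compact group containing Thompson's group $T$ as a lattice has a compact open normal subgroup. This answers a question of Le Boudec and Wesolek. The result holds for every countable locally moving group of the circle whose stabilizer URS has a co-amenable envelope. Using the recent theorem that $F$ is not amenable, we also prove it for the groups $F_n$. In both cases we show that the action on the circle, or on the line, can be recovered from a measure equivalence coupling.
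\end{abstract}

\maketitle

\section{Introduction}

Every countable group $\Gamma$ has some obvious lattice embeddings: it is a lattice in $K \rtimes \Gamma$ whenever $K$ is compact, and in any group containing $K \rtimes \Gamma$ as an open subgroup of finite index. We call $\Gamma$ \textbf{lattice rigid} if there are no others, that is, if every locally compact group containing $\Gamma$ as a lattice has a compact open normal subgroup. This article is about lattice rigidity for Thompson's groups and for other groups of homeomorphisms in dimension one.

Furman classified the lattice embeddings of higher rank lattices \cite{Fur01}. Bader--Furman--Sauer proved that for a wide class of groups, a lattice embedding is essentially of Lie type, $S$-arithmetic, or totally disconnected \cite{BFS20}. The last case has to be studied by other means; see \cite{MSSW} for results in geometric settings.

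For Thompson's group $T$, the strongest result we know of is due to Le Boudec and Wesolek \cite{LBW}. They showed that if $T$ is a lattice in a compactly generated group $G$, then, modulo a compact normal subgroup, $T$ lies in a cocompact normal subgroup $H$ of $G$ which is totally disconnected and topologically simple. They asked whether $H$ can be non-discrete. For Thompson's group $F$, they showed that a copy of $F$ in a totally disconnected locally compact group meets every compact open subgroup trivially. This does not decide whether $F$ is lattice rigid.

In \cite{LB}, Le Boudec introduced a way of studying the lattice embeddings of a group through the stabilizer uniformly recurrent subgroup (URS) of an extremely proximal action. His results require this URS to be amenable, and he notes that he has no application to groups acting on the circle. Here we adapt his strategy to actions whose stabilizers need not be amenable.

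\subsection*{The groups under consideration}

Let $Z$ be the circle $\Sp$ or the line $\R$, and let $\Gamma \leq \homeo^+(Z)$. An \textbf{arc} is an open subset of $Z$ homeomorphic to $\R$. For an arc $I$, let $\Gamma_I$ be the group of elements of $\Gamma$ whose support is a compact subset of $I$. The group $\Gamma$ is \textbf{locally moving} if for every arc $I$, the group $\Gamma_I$ has no fixed point in $I$. We write $\Gamma^0$ for the normal subgroup generated by all the $\Gamma_I$. On the circle, a locally moving action is minimal and extremely proximal, and $\Gamma^0$ is the envelope of its stabilizer URS in the terminology of \cite{LB}.

The Higman--Thompson groups $T_{n,r}$ are locally moving on the circle, and the groups $F_n$ are locally moving on $(0,1) \simeq \R$. Here $T = T_{2,1}$ and $F = F_2$.

\subsection*{Results}

\begin{thm} \label{thm-circle}
Let $\Gamma \leq \homeo^+(\Sp)$ be a countable locally moving group such that $\Gamma / \Gamma^0$ is amenable, and let $G$ be a locally compact group containing $\Gamma$ as a lattice. Then the action of $\Gamma$ on $\Sp$ extends to a continuous action of $G$, whose kernel is compact and open. In particular $\Gamma$ is lattice rigid.
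\end{thm}

Some comments are in order.

\begin{enumerate}[itemsep=1ex, leftmargin=0.7cm, label=\arabic*)]
\item The lattice may be non-uniform or infinitely generated, and no regularity is required of the homeomorphisms.

\item The condition on $\Gamma/\Gamma^0$ holds when $\Gamma$ is virtually simple. It also holds for all $T_{n,r}$. Indeed in this case $\Gamma^0$ has finitely many orbits of $n$-adic points, and the group of germs at such a point is abelian, so $\Gamma/\Gamma^0$ is virtually abelian.

\item The corresponding statement on the Cantor set is false. Some of the groups acting on trees studied in \cite{LB} are virtually simple, have an extremely proximal and non topologically free action on the boundary, and are not lattice rigid \cite{LB-wr}.
\end{enumerate}

The question of Le Boudec and Wesolek therefore has a negative answer. More precisely:

\begin{cor} \label{cor-T}
If $T$ is a lattice in a locally compact group $G$, then $G$ has a compact open normal subgroup $K$ such that $K \rtimes T$ has index at most two in $G$.
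\end{cor}

The case of the line requires a different argument. It also relies on the non-amenability of $F$, proved in the recent preprint \cite{OAI}. The next theorem is the only statement of this article that depends on that result.

\begin{thm} \label{thm-F}
Let $n \geq 2$, and let $G$ be a locally compact group containing $F_n$ as a lattice. Then the action of $F_n$ on $(0,1)$ extends to a continuous action of $G$, whose kernel is compact and open. In particular $F_n$ is lattice rigid, and has finite index in the automorphism group of each of its locally finite Cayley graphs.
\end{thm}

Both theorems come from a statement about measure equivalence. A \textbf{coupling} of two countable groups $\Gamma,\Lambda$ is a non-zero standard $\sigma$-finite measure space $\Omega$ with commuting measure preserving actions of $\Gamma$ and $\Lambda$, each of which is free and has a fundamental domain of finite measure.

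\begin{thm} \label{thm-coupling}
Let $\Gamma, \Lambda \leq \homeo^+(Z)$ be countable locally moving groups, and let $\Omega$ be a coupling of $\Gamma$ and $\Lambda$. Assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item \label{case-circle} $Z = \Sp$ and $\Gamma/\Gamma^0$ is amenable;
\item \label{case-line} $Z = (0,1)$, $\Lambda = F_n$, and $\Gamma_I$ is non-amenable for every arc $I$.
\end{enumerate}
Then there is a measurable map $\Omega \to \homeo(Z)$, $\omega \mapsto \Psi_\omega$, such that
\[ \Psi_{\gamma \lambda \omega} = \gamma \circ \Psi_\omega \circ \lambda^{-1} \]
for all $\gamma \in \Gamma$, $\lambda \in \Lambda$ and almost every $\omega$.
\end{thm}

This is a measured counterpart of Rubin's reconstruction theorem \cite{Rub} for these groups. When $\Gamma = \Lambda$ it is a form of tautness in the sense of \cite{BFS13}. The proof of \ref{case-line} also shows that $F_n$ is not measure equivalent to a direct product of two non-amenable groups (Corollary \ref{cor-product}).

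\subsection*{Questions}

On the circle our argument is purely dynamical, while on the line it uses the combinatorics of $F_n$. We leave the following open.

\begin{quest}
Is every countable locally moving group of the line lattice rigid? Can the assumption on $\Gamma/\Gamma^0$ be removed from Theorem \ref{thm-circle}?
\end{quest}

\subsection*{Outline of proofs and organization}

The method of \cite{LB} has three ingredients. First, the stabilizer URS fixes a point in every boundary, because it is amenable. Second, extreme proximality produces a gap: the stabilizers in another boundary cannot be larger, unless the whole envelope acts trivially \cite[\S 3.4--3.5]{LB}. Third, an argument of Furstenberg, which plays proximality against a finite invariant measure, carries information between a lattice and the ambient group \cite[\S 5.3]{LB}.

We follow this plan for the action of $\Gamma$ on the bundle of circles, or of lines, induced from $\Lambda$ by the coupling. Section \ref{sec-prelim} sets up the third ingredient. Section \ref{sec-circle} deals with the circle. There the fixed points come from wreath products inside $\Gamma$ rather than from amenability (Proposition \ref{prop-wreath}), and the gap is Proposition \ref{prop-gap}.

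On the line, invariant measures can sit at the two ends and then carry no information. In Section \ref{sec-line} we show by a percolation argument that a subgroup of $\Gamma$ with non-amenable centralizer has fixed intervals, in a measured sense (Proposition \ref{prop-commuting}). The gap is then Proposition \ref{prop-normal}. Section \ref{sec-proofs} contains the applications to lattices.

\section{Preliminaries} \label{sec-prelim}

\subsection{Conventions and terminology}

Locally compact groups are assumed second countable. This is no restriction for our results: a group with a countable lattice is $\sigma$-compact, hence second countable modulo a compact normal subgroup by the Kakutani--Kodaira theorem, and our lattices have no non-trivial finite normal subgroup.

A \textbf{segment} is a compact interval with non-empty interior inside an arc. Closed subsets of a locally compact space carry the Chabauty topology, and open subsets are given the Borel structure of their complements. Since $\Gamma$ and $\Lambda$ are countable, we discard invariant null sets without further mention.

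\subsection{Locally moving groups}

In this paragraph and the next, $\Gamma \leq \homeo^+(Z)$ is countable and locally moving. The first lemma is standard. The non-linearity argument is the one given in \cite[\S 4]{LB}.

\begin{lem} \label{lem-basic}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item \label{basic-compress} If $I$ is an arc, $D \subset I$ a segment and $U \subset I$ an arc, then $\gamma(D) \subset U$ for some $\gamma \in \Gamma_I$.
\item \label{basic-wander} For every segment $D$ there is $t \in \Gamma$ such that the sets $t^k(D)$, $k \in \Z$, are pairwise disjoint.
\item \label{basic-linear} $\Gamma$ is not linear, and every non-trivial normal subgroup of $\Gamma$ has trivial centralizer in $\homeo(Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
For every arc $J$, each $\Gamma_J$-orbit in $J$ accumulates at both ends of $J$. Write $I = (a,b)$ and $U = (u,v)$. First move $D$ to the left of $u$ by an element of $\Gamma_I$. Then move its left endpoint past $u$ by an element of $\Gamma_{(a,v)}$. This proves \ref{basic-compress}. For \ref{basic-wander}, take an arc $I \supset D$ and $t \in \Gamma_I$ moving $D$ to the right of itself.

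By \ref{basic-compress} no $\Gamma_I$ is abelian. So by \ref{basic-wander} the group $\Gamma$ contains $A \wr \Z$ for some finitely generated non-abelian group $A$. This wreath product is not residually finite by Gruenberg's theorem, hence not linear by Malcev's theorem.

Finally let $M$ be a normal subgroup, $1 \neq g \in M$, and $I$ an arc disjoint from $g(I)$. For $x,y \in \Gamma_I$ we have $[x,y] = [[x,g],y] \in M$. By \ref{basic-compress}, it follows that every arc contains the support of a non-trivial element of $M$. A homeomorphism centralizing $M$ therefore moves no arc off itself, and is trivial.
\end{proof}

The next lemma is a variant of the Mautner phenomenon.

\begin{lem} \label{lem-mautner}
Let $I = (a,b)$ be an arc, let $u<v$ be points of $I$, and consider a unitary representation of $\Gamma_I$ without non-zero invariant vectors. If $\xi$ is fixed by $\Gamma_{(a,v)}$ and $\eta$ is fixed by $\Gamma_{(u,b)}$, then $\langle \xi,\eta \rangle = 0$.
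\end{lem}

\begin{proof}
Choose $g_k \in \Gamma_{(u,b)}$ with $g_k(v) \to b$. The vector $g_k \xi$ is fixed by $\Gamma_{(a,g_k(v))}$. So every weak cluster point of $(g_k\xi)$ is fixed by $\Gamma_I$, and is zero. Hence $\langle \xi,\eta \rangle = \langle g_k \xi, \eta \rangle \to 0$.
\end{proof}

\subsection{Invariant random sets}

\begin{defi}
A partially ordered set $\mathcal{P}$ with an order preserving action of a group is \textbf{compressible} if for all $a,b \in \mathcal{P}$ some translate of $a$ is $\leq b$, and $a,b$ are joined by a finite sequence in which consecutive terms are comparable.
\end{defi}

\begin{lem} \label{lem-constant}
Let $\mathcal{P}$ be compressible, and let the same group act on a probability space, preserving the measure. Every equivariant map $a \mapsto E(a)$ from $\mathcal{P}$ to the measure algebra which preserves or reverses the order is constant.
\end{lem}

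\begin{proof}
By the first condition all the $E(a)$ have the same measure. So $E(a) = E(b)$ when $a,b$ are comparable, and the second condition concludes.
\end{proof}

By a \textbf{configuration space} $W$ we mean one of the following: the space $Z$ itself; the set of pairs of distinct points of $Z$, if $Z$ is the circle; one of the sets $\{p<q\}$ and $\{p>q\}$ in $Z^2$, if $Z$ is the line. A \textbf{box} is a subset of $W$ which is a segment or a product of two segments.

Boxes, ordered by inclusion, form a compressible set for $\Gamma$. Indeed, to map $D_1 \times D_2$ into $D_1' \times D_2'$, first use Lemma \ref{lem-basic} to map both $D_1$ and $D_2$ into $D_1'$. Then move the image of $D_2$ into $D_2'$ within the complement of the image of $D_1$. The second condition holds because $W$ is connected. The same is true of the boxes with endpoints in a given dense invariant set, and of the non-dense arcs of $\Sp$.

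\begin{prop} \label{prop-random}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item \label{random-open} A $\Gamma$-invariant random open subset of a configuration space $W$ is almost surely empty or equal to $W$.
\item \label{random-homeo} The only probability measure on $\homeo(Z)$ invariant under conjugation by $\Gamma$ is the Dirac mass at the identity.
\item \label{random-measure} $\Gamma$ preserves no probability measure on $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
For \ref{random-open}, apply Lemma \ref{lem-constant} to the events that the open set contains a given box, and cover $W$ by a countable basis of boxes. For \ref{random-homeo}, the complement in $W \subset Z^2$ of the graph of a homeomorphism is open and non-empty. So by \ref{random-open} the graph almost surely lies in the diagonal. For \ref{random-measure}, all segments would have the same measure, which is impossible.
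\end{proof}

\subsection{Couplings and fields}

Let $\Omega$ be a coupling of countable groups $\Gamma$ and $\Lambda$. After normalization, $X = \Lambda \backslash \Omega$ carries a $\Gamma$-invariant probability measure, and $X' = \Gamma \backslash \Omega$ carries a $\Lambda$-invariant probability measure.

Let $E$ be a Borel $\Lambda$-space. A \textbf{field} with values in $E$ is a measurable $\Lambda$-equivariant map $f: \Omega \to E$, considered up to null sets. The group $\Gamma$ acts on fields by $(\gamma f)(\omega) = f(\gamma^{-1} \omega)$. A $\Gamma$-invariant field descends to a $\Lambda$-equivariant map $X' \to E$, whose law is a $\Lambda$-invariant probability measure on $E$. Together with Proposition \ref{prop-random} this gives our version of Furstenberg's argument.

\begin{lem} \label{lem-transfer}
Assume that $\Lambda$ is locally moving on $Z$. Then a $\Gamma$-invariant field of open subsets of a configuration space $W$ takes only the values $\emptyset$ and $W$, and there is no $\Gamma$-invariant field of probability measures on $Z$. \qed
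\end{lem}

\section{Groups acting on the circle} \label{sec-circle}

In this section $\Gamma$, $\Lambda$ and $\Omega$ are as in Theorem \ref{thm-coupling}\ref{case-circle}. Let $Q$ be the set of fields with values in $\prob(\Sp)$. By restriction to a fundamental domain for $\Lambda$, it is a weak* compact, convex and metrizable subset of the dual of $L^1(X, C(\Sp))$. The group $\Gamma$ acts on $Q$ by affine homeomorphisms.

For $\mu \in \prob(\Sp)$ and $p,q \in \Sp$, we write $\hat{\mu}(p,q) = \mu([p,q))$, with the convention $[p,p) = \emptyset$.

\subsection{Wreath products}

The use of a Bernoulli shift in the next proof is taken from Monod's work on the bounded cohomology of lamplighter groups \cite{Mon}.

\begin{prop} \label{prop-wreath}
Let $A \leq \Gamma$ and $t \in \Gamma$ be such that the conjugates $t^k A t^{-k}$, $k \in \Z$, pairwise commute. Then $A$ fixes a point in $Q$.
\end{prop}

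\begin{proof}
The group $A \wr \Z$ acts on $\Omega$ through the natural homomorphism to $\Gamma$. Let $Y = A^{\Z}$, with the power of a fully supported probability measure on $A$. The group $A \wr \Z$ acts on $Y$ preserving the measure class: $\bigoplus A$ acts by left multiplication, and $t$ by the shift. So it acts on the compact convex set of fields $\phi: \Omega \times Y \to \prob(\Sp)$, where $\Lambda$ acts trivially on $Y$.

Fix $\mu_0 \in Q$. For a finite set $S \subset \Z$, let $y_S \in A^S$ be the restriction of $y \in Y$. The field $(\omega,y) \mapsto \mu_0(y_S^{-1} \omega)$ is fixed by $A^S$. By compactness $\bigoplus A$ has fixed points, and $t$ fixes one of them. So there is a field $\phi$ fixed by $A \wr \Z$. It remains to prove that $\phi(\omega,y)$ does not depend on $y$.

The function
\[ \Theta(\mu_1,\mu_2,\mu_3,\mu_4) = \iint \big( \hat{\mu}_1(p,q) - \hat{\mu}_2(p,q) \big)^2 \, d\mu_3(p) \, d\mu_4(q) \]
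is Borel and invariant under $\homeo^+(\Sp)$. Therefore $\Theta(\phi(\omega,y_1), \ldots, \phi(\omega,y_4))$ defines a $t$-invariant function on $X \times Y^4$. Since the shift on $Y^4$ is mixing, this function depends only on the variable in $X$.

Fix a typical $\omega$, and write $\mu_y = \phi(\omega,y)$ and $\mu = \int \mu_y \, dy$. Integrating over $y_3$ and $y_4$, we see that the distance between $\hat{\mu}_{y_1}$ and $\hat{\mu}_{y_2}$ in $L^2(\mu \otimes \mu)$ is almost surely constant. In a separable metric space, two independent variables with the same law are $\eps$-close with positive probability, for every $\eps>0$. So the constant is zero. Hence for almost every $y$ we have $\hat{\mu}_y = \hat{\mu}$ in $L^2(\mu \otimes \mu)$.

By Fubini's theorem there is $p$ such that for almost every $y$, the equality $\mu_y([p,q)) = \mu([p,q))$ holds for $\mu$-almost every $q$. Order the circle linearly, starting at $p$, and let $r \in \Sp$. If $\{q \geq r\}$ is $\mu$-null, then $\mu([p,r)) = 1$. Otherwise $\mu([p,r))$ is the $\mu$-essential infimum of $\mu([p,q))$ over $q \geq r$. In both cases $\mu_y([p,r)) \leq \mu([p,r))$ for almost every $y$. The two sides have the same integral over $Y$, so they are almost surely equal. Letting $r$ range over a countable dense set, we obtain $\mu_y = \mu$ for almost every $y$.
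\end{proof}

Let $\D$ be the set of segments with endpoints in a fixed countable dense $\Gamma$-invariant set. For $D \in \D$, let $Q_D$ be the set of fixed points of $\Gamma_{\Sp \setminus D}$ in $Q$. It is non-empty by Lemma \ref{lem-basic}\ref{basic-wander} and Proposition \ref{prop-wreath}. By compactness, the group $\Gamma_{\Sp \setminus \{z\}}$ also fixes a point in $Q$, for every $z \in \Sp$.

Choose a dense sequence $(\mu_k)_{k \geq 1}$ in $Q_D$, put $\sigma_D = \sum 2^{-k} \mu_k$, and let $S_D(\omega)$ be the support of $\sigma_D(\omega)$. The fields supported in $S_D$ form a closed subset of $Q$, so every element of $Q_D$ is supported in $S_D$. Thus $S_D$ does not depend on the choice of $(\mu_k)$, and
\[ S_{\gamma D}(\gamma \lambda \omega) = \lambda S_D(\omega), \qquad S_D(\omega) \subset S_{D'}(\omega) \ \text{ if } D \subset D'. \]

\subsection{A gap property}

We now show that the sets $S_D$ cannot all be full, since otherwise the envelope $\Gamma^0$ would have a fixed point.

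\begin{prop} \label{prop-gap}
For almost every $\omega$ there is $D \in \D$ such that $S_D(\omega) \neq \Sp$.
\end{prop}

\begin{proof}
The set of $\omega$ for which this fails is invariant under $\Gamma \times \Lambda$. If it is not null, it is itself a coupling, so we may assume that it is all of $\Omega$.

Fix $D \in \D$, and write $I = \Sp \setminus D$ and $\sigma = \sigma_D$. Let $\mathcal{H}$ be the separable Hilbert space of $\Lambda$-invariant functions $f$ on $\Omega \times \Sp \times \Sp$ such that
\[ \|f\|^2 = \int_X \iint |f(\omega,p,q)|^2 \, d\sigma(\omega)(p) \, d\sigma(\omega)(q) \, d\omega < \infty. \]
Since $\Gamma_I$ fixes $\sigma$, it acts unitarily on $\mathcal{H}$, and $\nu \mapsto \hat{\nu}$ is a $\Gamma_I$-equivariant map $Q \to \mathcal{H}$. This map is injective, because $\sigma(\omega)$ has full support and the measure of $[p,q)$ is left continuous in $q \neq p$.

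For each $z \in I$ choose $\nu_z \in Q$ fixed by $\Gamma_{\Sp \setminus \{z\}}$. Let $\xi_z$ be the component of $\hat{\nu}_z$ orthogonal to the $\Gamma_I$-invariant vectors. By Lemma \ref{lem-mautner} the vectors $\xi_z$, $z \in I$, are pairwise orthogonal. By separability $\xi_z = 0$ for some $z$.

The stabilizer $H$ of this $\nu_z$ contains both $\Gamma_I$ and $\Gamma_{\Sp \setminus \{z\}}$. The first group moves $z$, and the second acts minimally on $\Sp \setminus \{z\}$, so the orbit $Hz$ is dense. Moreover $H$ contains $\Gamma_{\Sp \setminus \{z'\}}$ for all $z' \in Hz$. Hence $H$ contains every element of $\Gamma$ that is trivial on an arc, and $\Gamma^0 \leq H$. As $\Gamma/\Gamma^0$ is amenable, $\Gamma$ fixes a point in $Q$. This contradicts Lemma \ref{lem-transfer}.
\end{proof}

\subsection{The proof of Theorem \ref{thm-coupling}\ref{case-circle}}

We use extreme proximality on each side of the coupling in turn.

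For a non-dense arc $U$, let $E(U)$ be the set of $\omega$ such that $S_D(\omega) \subset U$ for some $D \in \D$. This set is $\Gamma$-invariant, so it defines an event in $X'$. By Lemma \ref{lem-constant} applied to $\Lambda$, all these events coincide. By Proposition \ref{prop-gap}, countably many of them cover $X'$. So each is conull.

Applying this to two disjoint arcs, we find for almost every $\omega$ segments $D_1,D_2 \in \D$ such that
\begin{equation} \label{eq-disjoint}
S_{D_1}(\omega) \cap S_{D_2}(\omega) = \emptyset.
\end{equation}
After shrinking them, we may assume that $D_1$ and $D_2$ are disjoint. For a given box $D_1 \times D_2$, condition \eqref{eq-disjoint} is $\Lambda$-invariant, so it defines an event in $X$. By Lemma \ref{lem-constant} applied to $\Gamma$, these events coincide. Therefore, for almost every $\omega$, \eqref{eq-disjoint} holds for all disjoint $D_1,D_2 \in \D$.

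Now consider
\[ \mathcal{R}_\omega = \left\{ (p,z) \in \Sp \times \Sp \, : \, p \in S_D(\omega) \text{ for every } D \in \D \text{ with } z \in \mathrm{int}(D) \right\}. \]
This set is closed, depends measurably on $\omega$, and satisfies $\mathcal{R}_{\gamma\lambda\omega} = (\lambda,\gamma) \mathcal{R}_\omega$. By compactness every $z$ is related to some $p$, and by \eqref{eq-disjoint} every $p$ is related to at most one $z$. The points $p$ related to no $z$ form a $\Gamma$-invariant field of proper open subsets of $\Sp$, which is empty by Lemma \ref{lem-transfer}. So $\mathcal{R}_\omega$ is the graph of a continuous surjection $\Psi_\omega : \Sp \to \Sp$, and $\Psi$ has the required equivariance.

Finally the sets $\{(p,q) : \Psi_\omega(p) \neq \Psi_\omega(q)\}$ form a $\Gamma$-invariant field of non-empty open subsets of the space of pairs of distinct points. By Lemma \ref{lem-transfer}, $\Psi_\omega$ is injective. \qed

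\section{The groups $F_n$} \label{sec-line}

In this section $\Lambda = F_n$, the group of increasing piecewise affine homeomorphisms of $[0,1]$ with finitely many breakpoints, all in $\Z[1/n]$, and with slopes in $n^{\Z}$. Until \S \ref{subsec-line-proof}, $\Gamma$ is an arbitrary countable group and $\Omega$ is a coupling of $\Gamma$ and $\Lambda$.

\subsection{Charts and trees}

We use the commensurated set that underlies the proper actions of Thompson's groups on Hilbert space \cite{Far,Hug}.

A \textbf{standard interval} is an interval $[j/n^k, (j+1)/n^k] \subset [0,1]$. Let $\I$ be the set of increasing affine maps from $[0,1]$ onto standard intervals. A \textbf{chart} is a map $\lambda \circ e$ with $\lambda \in \Lambda$ and $e \in \I$. The group $\Lambda$ acts on the countable set $\E$ of charts. The \textbf{children} of a chart $e$ are the charts $x \mapsto e((x+i)/n)$, $0 \leq i < n$. A chart is \textbf{interior} if its image lies in $(0,1)$.

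A \textbf{tree} is a subset of $\E$ of the form $\tau = \lambda \I$. It is a rooted $n$-ary tree with root $\lambda$, in which ancestry corresponds to inclusion of images. We write $\tau^{\leq r}$ for the set of charts of depth at most $r$ in $\tau$.

\begin{lem} \label{lem-trees}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item \label{trees-comm} Any two trees have finite symmetric difference.
\item \label{trees-proper} A cofinite subset of a tree is contained in only finitely many trees.
\item \label{trees-desc} Two charts whose images have a common interior point have a common descendant.
\item \label{trees-compress} The interior charts, ordered by descent, form a compressible set for $\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
An element of $\Lambda$ maps every small enough standard interval affinely onto a standard interval. This gives \ref{trees-comm}, and \ref{trees-desc} follows.

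For \ref{trees-proper}, we may assume that the subset contains all charts of some depth $k$ in $\I$. If $\lambda \I$ contains it, then $\lambda^{-1}$ maps each of the $n^k$ corresponding intervals affinely onto a standard interval. There are only finitely many subdivisions of $[0,1]$ into $n^k$ standard intervals, hence finitely many such $\lambda$.

For \ref{trees-compress}, the number of pieces in a subdivision of $[0,j/n^k]$ into standard intervals is congruent to $j$ modulo $n-1$, and can be increased by $n-1$ at will. Hence two interior charts of $\I$ with the same value of $j$ modulo $n-1$ lie in the same $\Lambda$-orbit. All residues occur among the children of a chart of $\I$, which gives the first condition. The second follows from \ref{trees-desc} and the connectedness of $(0,1)$.
\end{proof}

Choose a fundamental domain for $\Lambda$ in $\Omega$, and let $\omega \mapsto \tau(\omega)$ be the field of trees which equals $\I$ on this domain. Each level set of $\tau$ has finite measure, so it meets almost every $\Gamma$-orbit in a finite set. Thus
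\begin{equation} \label{eq-finite}
\text{for almost every $\omega$, the map $\gamma \mapsto \tau(\gamma \omega)$ is finite-to-one.}
\end{equation}

Let $\mathcal{K}$ be the Hilbert space of fields $\xi : \Omega \to \ell^2(\E)$ such that $\int_X \|\xi(\omega)\|^2 < \infty$. It is a unitary representation of $\Gamma$. Given $A \leq \Gamma$, choose an orthonormal basis $(\xi_k)_{k \geq 1}$ of the space of $A$-invariant vectors, and set $\xi_A = \sum 2^{-k} |\xi_k|$. Let $P_A(\omega) \subset \E$ be the support of $\xi_A(\omega)$.

The vector $\xi_A$ is $A$-invariant, and every $A$-invariant vector is supported in $P_A$. It follows that
\[ P_{\gamma A \gamma^{-1}}(\gamma \lambda \omega) = \lambda P_A(\omega), \qquad P_{A'}(\omega) \subset P_A(\omega) \ \text{ if } A \leq A'. \]
Moreover $P_A(\omega)$ is closed under taking children. Indeed the square root of the push-forward of $\xi_A^2$ under the $i$-th child map is again an $A$-invariant vector.

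\subsection{A criterion for amenability}

Let $B \leq \Gamma$ be generated by a finite symmetric set $\Sigma$, and let $\Omega_0 \subset \Omega$ be a non-null subset invariant under $B \times \Lambda$. Given $0<\theta<1$, we \textbf{mark} each chart independently with probability $\theta$. Formally, we pass to $\widetilde{\Omega} = \Omega_0 \times \{0,1\}^{\E}$, on which $\Lambda$ acts diagonally and $B$ acts on the first factor only. In particular the marks do not change along a $B$-orbit. We keep the letter $\omega$ for points of $\widetilde{\Omega}$. Probabilities of $\Lambda$-invariant sets are computed in $\Lambda \backslash \widetilde{\Omega}$, with its normalized $B$-invariant measure.

Suppose we are given a $\Lambda$-invariant measurable subset of $\widetilde{\Omega}$, whose points we call \textbf{good}. The \textbf{cluster} $C(\omega)$ of a good point $\omega$ is the connected component of $1$ in $\{b \in B : b\omega \text{ is good}\}$, where $b$ is joined to $sb$ for $s \in \Sigma$. We say that the good set is \textbf{confining} if for almost every good $\omega$, the intersection of the trees $\tau(b\omega)$, $b \in C(\omega)$, is cofinite in $\tau(\omega)$.

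The following is the mass transport argument of Benjamini--Lyons--Peres--Schramm \cite{BLPS}.

\begin{lem} \label{lem-amenable}
Assume that for every $\eps>0$ there is, for some $\theta$, a confining set of probability at least $1-\eps$. Then $B$ is amenable.
\end{lem}

\begin{proof}
Clusters are finite by Lemma \ref{lem-trees}\ref{trees-proper} and \eqref{eq-finite}. Let $\partial C$ be the set of elements of $C$ with a neighbour outside $C$. For $b \in C(\omega)$ we have $C(b\omega) = C(\omega) b^{-1}$. By invariance of the measure,
\[ \int_{\text{good}} \frac{|\partial C(\omega)|}{|C(\omega)|} \, d\omega = \mathbb{P}\big( \omega \text{ is good and } 1 \in \partial C(\omega) \big) \leq |\Sigma| \eps. \]
So some cluster satisfies $|\partial C|/|C| \leq |\Sigma| \eps / (1-\eps)$, and F\o lner's criterion applies.
\end{proof}

Both applications of this lemma start with the same choices. Given $\eps>0$, we choose first an integer $r$ and then a small $\theta$, so that each of the following holds with probability at least $1-\eps$:
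\begin{enumerate}[label=(G\arabic*)]
\item \label{G1} $\tau(\omega) \setminus \tau(s\omega) \subset \tau(\omega)^{\leq r}$ for all $s \in \Sigma$;
\item \label{G2} no chart of $\tau(\omega)^{\leq r}$ is marked.
\end{enumerate}
If all good points satisfy \ref{G1} and \ref{G2}, then the set of marked charts of $\tau(b\omega)$ is the same for all $b \in C(\omega)$.

\subsection{Commuting subgroups and normal subgroups}

The next proposition is the substitute for Proposition \ref{prop-wreath}. Its statement is in the spirit of the solidity theorems of Ozawa \cite{Oza}, and of Shalom's theorem on the reduced cohomology of products \cite{Sha}.

\begin{prop} \label{prop-commuting}
Let $A,B \leq \Gamma$ be commuting subgroups, with $B$ non-amenable. Then $P_A(\omega) \neq \emptyset$ for almost every $\omega$.
\end{prop}

\begin{proof}
We may assume that $B$ is generated by a finite symmetric set $\Sigma$. The set $\Omega_0 = \{\omega : P_A(\omega) = \emptyset\}$ is invariant under $A$, $B$ and $\Lambda$. Assume it is not null. Given $\eps>0$, choose $r$ and $\theta$ as above, and then $R>r$ such that
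\[ |\I^{\leq r}| \, (1-\theta)^{R-r} < \eps. \]

Let $\xi \in \mathcal{K}$ be the indicator function of $\tau(\omega)^{\leq R}$ for $\omega \in \Omega_0$, and zero elsewhere. It is orthogonal to the $A$-invariant vectors, so the closed convex hull of $A \xi$ contains $0$. Hence $\inf_{a \in A} \langle a^{-1} \xi, \xi \rangle = 0$, and there is $a \in A$ such that
\begin{equation} \label{eq-far}
\tau(\omega)^{\leq R} \cap \tau(a\omega)^{\leq R} = \emptyset
\end{equation}
with probability at least $1-\eps$. Write $\tau_0(\omega) = \tau(\omega)$ and $\tau_1(\omega) = \tau(a\omega)$. Since $a$ commutes with $B$ and preserves the measure, conditions \ref{G1} and \ref{G2} have the same probability for $\tau_1$ as for $\tau_0$.

Declare $\omega$ good if \ref{G1} and \ref{G2} hold for both $\tau_0$ and $\tau_1$, and if in addition:
\begin{enumerate}[label=(G\arabic*), start=3]
\item \label{G3} for $i=0,1$, every chart $e \in \tau_i(\omega)^{\leq r} \cap \tau_{1-i}(\omega)$ descends in at most $R$ generations from a marked chart of $\tau_{1-i}(\omega) \setminus \tau_i(\omega)$.
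\end{enumerate}
Suppose that \eqref{eq-far} holds, and let $e$ be as in \ref{G3}. Then $e$ has depth greater than $R$ in $\tau_{1-i}(\omega)$. Consider its $R$ nearest ancestors in that tree. Those which belong to $\tau_i(\omega)$ are ancestors of $e$ in $\tau_i(\omega)$, so there are at most $r$ of them. The probability that none of the others is marked is at most $(1-\theta)^{R-r}$. By the choice of $R$, condition \ref{G3} therefore fails with probability at most $3\eps$, and the good set has probability at least $1-7\eps$.

We claim that the good set is confining. Let $\omega$ be good. By \ref{G1} and \ref{G2}, the set $M$ of marked charts in $\tau_0(b\omega) \triangle \tau_1(b\omega)$ is the same for all $b \in C(\omega)$. It is finite by Lemma \ref{lem-trees}\ref{trees-comm}. Let $M'$ be the finite set of charts descending from $M$ in at most $R$ generations, and put $J(b) = \tau_0(b\omega) \cap \tau_1(b\omega)$.

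Let $b \in C(\omega)$, $s \in \Sigma$ and $e \in J(b) \setminus J(sb)$. By \ref{G1} we have $e \in \tau_i(b\omega)^{\leq r}$ for some $i$, so $e \in M'$ by \ref{G3}. Since the cluster is connected, $J(1) \setminus M'$ is contained in $J(b)$ for every $b \in C(\omega)$. This set is cofinite in $\tau(\omega)$, which proves the claim. By Lemma \ref{lem-amenable} the group $B$ is amenable, a contradiction.
\end{proof}

\begin{prop} \label{prop-normal}
If $N$ is a non-amenable normal subgroup of $\Gamma$, then $N$ has no non-zero invariant vector in $\mathcal{K}$.
\end{prop}

\begin{proof}
The field $P_N$ is $\Gamma$-invariant. Assume that $\Omega_0 = \{\omega : P_N(\omega) \neq \emptyset\}$ is not null. For interior charts $e$, the events $\{e \in P_N(\omega)\}$ in $X'$ all coincide, by Lemmas \ref{lem-constant} and \ref{lem-trees}\ref{trees-compress}. Every chart has an interior descendant. So for almost every $\omega \in \Omega_0$, the function $\xi_N(\omega)$ is positive on all interior charts.

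Let $B \leq N$ be finitely generated and non-amenable. Given $\eps>0$, choose $r$ and $\theta$ as before. Declare $\omega$ good if it satisfies \ref{G1} and \ref{G2}, and if $\xi_N(\omega) \geq \delta$ on all interior charts of $\tau(\omega)^{\leq r}$. For small $\delta>0$ the good set has probability at least $1 - 3\eps$.

Let $\omega$ be good. We have $\xi_N(b\omega) = \xi_N(\omega)$ for all $b \in B$. So an interior chart of $\tau(\omega)$ which is lost along the cluster belongs to the finite set $\{\xi_N(\omega) \geq \delta\}$. The other charts of $\tau(\omega)$ form two infinite branches. Almost surely each branch contains a marked chart, which remains in $\tau(b\omega)$ for all $b \in C(\omega)$, together with its descendants. Hence the good set is confining, and Lemma \ref{lem-amenable} gives a contradiction.
\end{proof}

\begin{cor} \label{cor-product}
There is no coupling of $F_n$ with a direct product of two non-amenable groups.
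\end{cor}

\begin{proof}
The first factor would have non-zero invariant vectors in $\mathcal{K}$ by Proposition \ref{prop-commuting}, and none by Proposition \ref{prop-normal}.
\end{proof}

\subsection{The proof of Theorem \ref{thm-coupling}\ref{case-line}} \label{subsec-line-proof}

Now $\Gamma$ is locally moving on $Z = (0,1)$, and all $\Gamma_I$ are non-amenable. The letters $u,v$ range over a countable dense $\Gamma$-invariant subset of $Z$. Let $U^-_u(\omega)$ be the union of the interiors of the images of the charts in $P_{\Gamma_{(u,1)}}(\omega)$. Define $U^+_u(\omega)$ in the same way from $P_{\Gamma_{(0,u)}}(\omega)$. Then
\[ U^{\pm}_{\gamma u}(\gamma\lambda\omega) = \lambda U^{\pm}_u(\omega). \]
The groups $\Gamma_{(0,u)}$ and $\Gamma_{(u,1)}$ commute, so these open sets are non-empty by Proposition \ref{prop-commuting}.

Let $u<v$. By Proposition \ref{prop-normal}, the group $\Gamma_{(0,1)}$ has no non-zero invariant vector in $\mathcal{K}$. So by Lemma \ref{lem-mautner} the non-negative vectors $\xi_{\Gamma_{(u,1)}}$ and $\xi_{\Gamma_{(0,v)}}$ are orthogonal, and hence have disjoint supports. These supports are closed under descent, so Lemma \ref{lem-trees}\ref{trees-desc} gives
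\begin{equation} \label{eq-sides}
U^-_u(\omega) \cap U^+_v(\omega) = \emptyset \quad \text{for } u<v.
\end{equation}
By Lemma \ref{lem-transfer} we have $\bigcup_u U^-_u(\omega) = \bigcup_v U^+_v(\omega) = Z$. Define
\[ \Psi_\omega(p) = \inf \{ u \, : \, p \in U^-_u(\omega) \}. \]
Then $\Psi_\omega \leq u$ on $U^-_u(\omega)$, and $\Psi_\omega \geq v$ on $U^+_v(\omega)$ by \eqref{eq-sides}. So $\Psi_\omega$ maps $Z$ to $Z$. It is measurable in $\omega$ and has the required equivariance.

The sets $\bigcup_{u<v} U^-_u(\omega) \times U^+_v(\omega)$ form a $\Gamma$-invariant field of non-empty open subsets of $Z^2$, on which $\Psi_\omega(p) < \Psi_\omega(q)$. By Lemma \ref{lem-transfer}, almost every such set contains $\{p<q\}$ or $\{p>q\}$. So $\Psi_\omega$ is strictly monotone.

The complement of the closure of $\Psi_\omega(Z)$ is a proper open subset of $Z$, which is $\Lambda$-invariant and $\Gamma$-equivariant as a function of $\omega$. It is empty by Lemma \ref{lem-transfer}, with the roles of $\Gamma$ and $\Lambda$ exchanged. A strictly monotone map $Z \to Z$ with dense image is a homeomorphism. \qed

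\section{The proofs of Theorems \ref{thm-circle} and \ref{thm-F}} \label{sec-proofs}

The first half of the following proof is Furman's method for turning an equivariant map on a coupling into a homomorphism \cite{Fur99,Fur01}; see also \cite{BFS13}.

\begin{prop} \label{prop-extend}
Let $\Gamma \leq \homeo^+(Z)$ be a countable locally moving group which is a lattice in $G$. Assume that there is a measurable map $\Psi: G \to \homeo(Z)$ such that $\Psi_{\gamma g \lambda^{-1}} = \gamma \Psi_g \lambda^{-1}$ for all $\gamma,\lambda \in \Gamma$ and almost every $g$. Then the action of $\Gamma$ on $Z$ extends to a continuous action of $G$, whose kernel is compact and open.
\end{prop}

\begin{proof}
Put $f(g,h) = \Psi_g^{-1} \Psi_{gh} \Psi_h^{-1}$. This map descends to $\Gamma \backslash G \times G/\Gamma$, and satisfies $f(g\gamma^{-1}, \gamma h) = \gamma f(g,h) \gamma^{-1}$. So its law is a probability measure on $\homeo(Z)$ invariant under conjugation by $\Gamma$. By Proposition \ref{prop-random}\ref{random-homeo}, we have $\Psi_{gh} = \Psi_g \Psi_h$ for almost every $(g,h)$. A measurable map to a Polish group with this property agrees almost everywhere with a continuous homomorphism $\rho$ \cite[Th.\ B.2 and B.3]{Zim}. By equivariance, $\rho(\gamma) = \gamma$ for $\gamma \in \Gamma$.

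Let $K = \ker \rho$ and $L = G/K$. A compact group of homeomorphisms of $Z$ is finite or conjugate into $\mathrm{O}(2)$, as one sees by averaging the Lebesgue measure. So all compact subgroups of $L$ are Lie groups. By the Gleason--Yamabe theorem, $L$ has an open subgroup which is a Lie group modulo a compact normal subgroup. Hence $L$ is a Lie group \cite{MZ}.

By Lemma \ref{lem-basic}\ref{basic-linear}, the adjoint representation of $L$ is not faithful on $\Gamma$. So a non-trivial normal subgroup of $\Gamma$ centralizes the identity component of $L$. By the same lemma this component is trivial. Thus $L$ is discrete and $K$ is open. Since $K \cap \Gamma = 1$, the open subgroup $K$ injects into $G/\Gamma$. It therefore has finite Haar measure, and is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-circle}]
The group $G$ is unimodular. So $G$, with its Haar measure and the actions of $\Gamma$ by left and right translations, is a coupling of $\Gamma$ with itself. Apply Theorem \ref{thm-coupling}\ref{case-circle} and Proposition \ref{prop-extend}.
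\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-T}]
Let $K$ be the kernel of the action of $G$ on the circle. The infinite simple group $T$ has finite index in the discrete group $G/K$, so it is normal. Its centralizer is trivial by Lemma \ref{lem-basic}\ref{basic-linear}. Hence $G/(K \rtimes T)$ embeds in $\mathrm{Out}(T)$, which has order two by a theorem of Brin \cite{Bri}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-F}]
For every arc $I$, the group $(F_n)_I$ contains a copy of $F_n$, and hence a copy of $F$ \cite{BCS}. So it is non-amenable by \cite{OAI}. The first assertion now follows from Theorem \ref{thm-coupling}\ref{case-line} and Proposition \ref{prop-extend}.

Let $G$ be the automorphism group of a locally finite Cayley graph of $F_n$. Then $F_n$ is a cocompact lattice in $G$, so $G$ has a compact open normal subgroup $K$. The orbits of $K$ form a partition of $F_n$ into finite sets which is invariant under left translations. They are therefore the cosets of a finite subgroup. Since $F_n$ is torsion free, $K$ is trivial. So $G$ is discrete, and $F_n$ has finite index in $G$.
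\end{proof}

\begin{thebibliography}{99}

\bibitem{BFS13} U.~Bader, A.~Furman and R.~Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. 194 (2013).

\bibitem{BFS20} U.~Bader, A.~Furman and R.~Sauer, \emph{Lattice envelopes}, Duke Math. J. 169 (2020).

\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm, \emph{Group-invariant percolation on graphs}, Geom. Funct. Anal. 9 (1999).

\bibitem{Bri} M.~Brin, \emph{The chameleon groups of Richard J. Thompson: automorphisms and dynamics}, Publ. Math. IH\'ES 84 (1996).

\bibitem{BCS} J.~Burillo, S.~Cleary and M.~Stein, \emph{Metrics and embeddings of generalizations of Thompson's group $F$}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{Far} D.~Farley, \emph{Proper isometric actions of Thompson's groups on Hilbert space}, Int. Math. Res. Not. (2003).

\bibitem{Fur99} A.~Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999).

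\bibitem{Fur01} A.~Furman, \emph{Mostow--Margulis rigidity with locally compact targets}, Geom. Funct. Anal. 11 (2001).

\bibitem{Hug} B.~Hughes, \emph{Local similarities and the Haagerup property}, with an appendix by D.~Farley, Groups Geom. Dyn. 3 (2009).

\bibitem{LB} A.~Le Boudec, \emph{Amenable uniformly recurrent subgroups and lattice embeddings}, Ergodic Theory Dynam. Systems 41 (2021).

\bibitem{LB-wr} A.~Le Boudec, \emph{Simple groups and irreducible lattices in wreath products}, Ergodic Theory Dynam. Systems 41 (2021).

\bibitem{LBW} A.~Le Boudec and P.~Wesolek, \emph{Commensurated subgroups in tree almost automorphism groups}, Groups Geom. Dyn. 13 (2019); arXiv:1604.04162.

\bibitem{MSSW} A.~Margolis, S.~Shepherd, E.~Stark and D.~Woodhouse, \emph{Graphically discrete groups and rigidity}, preprint (2023).

\bibitem{Mon} N.~Monod, \emph{Lamplighters and the bounded cohomology of Thompson's group}, Geom. Funct. Anal. 32 (2022).

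\bibitem{MZ} D.~Montgomery and L.~Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem{OAI} OpenAI, \emph{Thompson's group $F$ is nonamenable}, preprint (September 2026), \url{github.com/openai/math}.

\bibitem{Oza} N.~Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004).

\bibitem{Rub} M.~Rubin, \emph{On the reconstruction of topological spaces from their groups of homeomorphisms}, Trans. Amer. Math. Soc. 312 (1989).

\bibitem{Sha} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000).

\bibitem{Zim} R.~Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
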